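\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Brownian coagulation at positive volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spheres diffuse in $\R^d$ and merge on contact, conserving volume and center of mass. Smoluchowski predicted that in three dimensions, with Stokes--Einstein diffusivity, their number density decays like $1/t$. We prove his law up to constant factors for the particle system itself, at all times and uniformly over all sufficiently small volume fractions. More generally, if $d\geq2$ and a sphere of radius $r$ has diffusivity proportional to $r^{-a}$, then the typical radius grows like $t^{1/(2+a)}$ when $a>-2$, while gelation occurs when $a<-2$.
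\end{abstract}

\maketitle

\section{Introduction}

\emph{Brownian coagulation} is a system of spherical droplets that diffuse independently in $\R^d$. Two droplets that touch are replaced by one of their combined volume, which diffuses at a rate determined by its new radius. The model goes back to Smoluchowski \cite{smol}. Treating the droplets as uncorrelated, he predicted that a three-dimensional suspension with initial number density $n_0$, radius $r_0$ and diffusivity $D_0$ has number density
\begin{equation}\label{eq:smol}
\frac{n_0}{1+8\pi n_0r_0D_0t}
\end{equation}
at time $t$. When the diffusivity is proportional to $r^{-a}$, similar reasoning predicts a typical radius of order $t^{1/(2+a)}$; see \cite{BS,siggia,meakin}.

Lang and Nguyen \cite{LN} justified Smoluchowski's theory, for spheres of fixed size, in a \emph{kinetic limit}. In this limit the volume fraction tends to zero and each particle is followed for a bounded number of collisions. Later work in the same regime includes \cite{sznitman} and, with mass-dependent motion, \cite{norris,HR}; see \cite{hammond} for a survey. Nota and Vel\'azquez \cite{NV} ruled out infinite chain reactions for a single sphere growing among dilute fixed obstacles.

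Long-time results are available for coalescing random walk, whose particles have neither size nor mass \cite{BG,vdBK,FHJ,HLYZ}. They rest on duality, monotonicity or correlation inequalities, which are not available once a merger changes the radius and the speed. Mass-dependent speeds have been handled on the line \cite{konarovskyi,BPS}. For deterministic coarsening, the method of Kohn and Otto \cite{KO} gives one-sided bounds averaged in time. We know of no earlier proof of either side of Smoluchowski's law for growing droplets at a fixed volume fraction and arbitrarily large times.

We prove both sides, together with the growth law in every dimension $d\geq2$. The main tool is the size-biasing argument that Foxall, Hutchcroft and Junge \cite{FHJ} used to show that coalescing random walk is recurrent on unimodular graphs. The following cases are covered.

\begin{enumerate}[label=(\roman*)]
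\item Droplets in a viscous fluid in dimension $d\geq3$. The Stokes--Einstein relation gives $a=d-2$, and the radius grows like $t^{1/d}$.
\item Clusters that move by rearranging their atoms, as in the theory of Binder and Stauffer \cite{BS}. The values $a=d$ and $a=d+1$ give the growth laws $t^{1/(d+2)}$ and $t^{1/(d+3)}$.
\item Droplets of constant diffusivity, whose radius grows like $t^{1/2}$.
\end{enumerate}

\subsection*{Definitions and theorem statement}

Fix $d\geq2$, $a\in\R$ and $\eps>0$. There are $M$ \emph{particles}, with possibly random initial positions $x_1,\dots,x_M\in[0,L]^d$, where $L=M^{1/d}$. A \emph{droplet} is a set of particles together with a center. A droplet of $m$ particles has \emph{mass} $m$. It occupies the closed ball of radius $r(m)$ about its center and has diffusivity $D(m)$, where
\[
r(m)=\eps m^{1/d},\qquad D(m)=m^{-a/d}.
\]
The \emph{volume fraction} is $\omega_d\eps^d$, where $\omega_d$ is the volume of the unit ball.

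Let $B_1,\dots,B_M$ be independent Brownian motions in $\R^d$ with generator $\Delta$, independent of the initial positions. Each particle starts as a droplet of mass one. Between mergers, the center of a droplet with mass $m$ and smallest label $k$ obeys $dX=\sqrt{D(m)}\,dB_k$. When two balls meet, droplets with masses $m,m'$ and centers $X,X'$ merge into one with center $(mX+m'X')/(m+m')$. The new ball may meet others. In that case we keep merging pairs that meet, one pair at a time in any fixed order, until the balls are disjoint. Overlaps at time zero are resolved in the same way. There are fewer than $M$ mergers, so the process is well defined, and we take it to be right-continuous.

We need the initial positions not to be too clumped. Given $A\geq1$, put
\[
Z_i=\sup_{\ell\geq0}\bigl(\#\{j\colon|x_j-x_i|\leq\ell\}-A\ell^d\bigr)\geq1,
\]
and call the initial positions \emph{$A$-spread} if $M^{-1}\sum_i\E Z_i^2\leq A$. For a large enough $A=A(d)$ this holds when the points are at mutual distance at least one. It also holds when they are independent and uniform in the cube. Indeed, if $A\geq2e\omega_d$ and $Z_i>k$, then for some $n\geq k$ the ball of volume $n/2e$ about $x_i$ contains at least $n$ other points. For each $n$ this has probability at most $(n/2e)^n/n!\leq2^{-n}$.

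Let $X_i(t)$ and $N_i(t)$ be the center and mass of the droplet that contains particle $i$ at time $t$. The \emph{clock} of particle $i$ is
\[
\tau_i(t)=\int_0^tD(N_i(u))\,du.
\]
We tag an independent uniformly chosen particle, and write $N_t$ and $\tau_t$ for its mass and clock. Let $n_t$ be the number of droplets and $\rho_t=\E n_t/M$ the number density. If every particle sends a unit of weight to its droplet, then a droplet of mass $m$ receives $m$ units. Hence $N_t$ is a size-biased droplet mass, and
\begin{equation}\label{eq:sizebias}
\rho_t=\E[1/N_t].
\end{equation}

For $\eps\leq1/4$ define
\[
h=\begin{cases}\eps^{d-2}&d\geq3,\\ 1/\log(1/\eps)&d=2,\end{cases}
\qquad\gamma=\frac{2+a}{d},
\]
and for $a>-2$ let $s(t)=(1+ht)^{1/\gamma}$. Throughout, $\limsup$ and $\liminf$ refer to the thermodynamic limit $M\to\infty$, with $\eps$ and $t$ fixed. The positive constants $c$ and $C$ depend only on $d$, $a$, $A$ and any indicated subscripts. In particular they do not depend on $\eps$, $t$ or $M$.

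\begin{theorem}\label{thm:main}
Let $d\geq2$, $a>-2$ and $A\geq1$. There is $\eps_0=\eps_0(d,A)>0$ such that the following hold for all $\eps\leq\eps_0$, all $A$-spread initial positions and all $t\geq0$.
\begin{enumerate}[label=(\roman*)]
\item For every $K\geq1$,
\[
\limsup\P\bigl(N_t\notin[s(t)/K,\,Ks(t)]\bigr)\leq CK^{-c}.
\]
\item If moreover $a\geq d-2$ and $a>0$, then
\[
\frac{c}{s(t)}\leq\liminf\rho_t\leq\limsup\rho_t\leq\frac{C}{s(t)}.
\]
\end{enumerate}
\end{theorem}

Some restriction on $\eps$ is necessary. If the volume fraction $\phi$ exceeds one, then the balls can only be disjoint at time zero if one of them has radius at least $(\phi^{1/d}-1)L/2$. The theorem identifies orders of magnitude only. We do not prove that $s(t)\rho_t$ or the law of $N_t/s(t)$ converges.

The argument of \cite{FHJ} combines the analogue of \eqref{eq:sizebias} with a bound on the number of particles that have joined a tagged one. That bound is linear in the total jump rate accumulated along the tagged path. Our version replaces the accumulated rate by the clock.

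\begin{proposition}\label{prop:upper}
Let $a\in\R$, let $\eps\leq\eps_0(d,A)$, and let the initial positions be $A$-spread. Then for all $M$, all $t\geq0$ and all $m\geq1$,
\[
\P(N_t\geq m)\leq C\,(1+h\,\E\tau_t)\,m^{-2/d}.
\]
\end{proposition}

When $a>0$, light droplets are fast. To bound the clock we must therefore also show that the tagged particle does not stay light for long.

\begin{proposition}\label{prop:lower}
Let $\eps\leq1/4$, $m\geq1$ and $t>0$. The following hold for any initial positions in $[0,L]^d$.
\begin{enumerate}[label=(\roman*)]
\item If $a>-2$ and $0<\theta<1$, then $\limsup\P(N_t\leq m)\leq C_\theta\,(m^\gamma/ht)^\theta$.
\item If $a<-2$, then $\limsup\P(N_t\leq m)\leq C(ht)^{-1/3}$.
\item If $d\geq3$ and $a=d-2$, then $\limsup\rho_t\leq C/(1+ht)$.
\end{enumerate}
\end{proposition}

In \cite{FHJ} the tagged path is a random walk, and duality with the voter model controls the mass that it meets. Here the tagged path depends on all the other droplets and jumps at mergers. In Section~\ref{sec:shadows} we delete these jumps to obtain the \emph{shadow} of a particle. Lemma~\ref{lem:shadow} shows that the shadow stays within a bounded number of radii of the droplet, whatever chain reactions occur. The difference of two shadows is a time-changed Brownian motion, so Lemma~\ref{lem:hit} can bound the chance that two particles merge in terms of how far they travel. (Pairs of walkers with varying rates are used in a similar way in \cite{CRS}.) A mass transport then charges all of the travel to the tagged particle, which gives Proposition~\ref{prop:upper}.

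Proposition~\ref{prop:lower} starts from the pigeonhole argument of Bramson and Griffeath \cite{BG}, in which nearby particles are paired and given a chance to meet. Our droplets move on very different time scales, so in Lemma~\ref{lem:pair} each pair is replaced as soon as its own attempt is over.

We first deduce the theorem from the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $s=s(t)$. For $m\geq1$ and $0<\theta<1$ we have
\begin{equation}\label{eq:lowtail}
\limsup\P(N_t\leq m)\leq C_\theta(m/s)^{\theta\gamma}.
\end{equation}
This follows from Proposition~\ref{prop:lower}(i) if $ht\geq1$, and is trivial otherwise because then $s^\gamma\leq2$. Given $0<\kappa<\gamma$, choose $\theta$ with $\theta\gamma>\kappa$. Splitting into dyadic ranges gives
\begin{equation}\label{eq:negmom}
\limsup\E N_t^{-\kappa}\leq s^{-\kappa}+C_\kappa\sum_{k\geq0\colon2^k\leq s}2^{-k\kappa}(2^{k+1}/s)^{\theta\gamma}\leq C_\kappa s^{-\kappa}.
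\end{equation}

Let $y(t)=1+h\E\tau_t$. We claim that
\begin{equation}\label{eq:clock}
\limsup y(t)\leq Cs^{2/d}.
\end{equation}
Suppose first that $a>0$. Since $D\leq1$, the reverse Fatou lemma and \eqref{eq:negmom} with $\kappa=a/d$ give
\[
\limsup h\E\tau_t\leq Ch\int_0^t(1+hu)^{-a/(2+a)}\,du\leq C(1+ht)^{2/(2+a)}=Cs^{2/d}.
\]
Now suppose that $-2<a\leq0$. Since $-a/d<2/d$, integrating the tail bound of Proposition~\ref{prop:upper} gives $\E D(N_t)\leq Cy(t)^{-a/2}$. Thus $y'\leq Chy^{-a/2}$ almost everywhere, and so $y(t)^{1+a/2}\leq1+Cht$. This proves \eqref{eq:clock} in both cases.

By \eqref{eq:clock} and Proposition~\ref{prop:upper},
\[
\limsup\P(N_t\geq Ks)\leq CK^{-2/d}.
\]
Together with \eqref{eq:lowtail} this proves (i). Fix $K$ for which the right side is at most $1/2$. Then \eqref{eq:sizebias} gives $\liminf\rho_t\geq1/(2Ks)$.

It remains to prove the upper bound in (ii). If $a>d-2$ then $\gamma>1$, and we use \eqref{eq:sizebias} and \eqref{eq:negmom} with $\kappa=1$. If $a=d-2>0$ then $s=1+ht$, and we use Proposition~\ref{prop:lower}(iii).
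\end{proof}

Taking $d=3$ and $a=1$ gives \eqref{eq:smol} up to constants. To restore physical units, measure length in units of $n_0^{-1/3}$ and time in units of $n_0^{-2/3}/D_0$. Then $\eps=r_0n_0^{1/3}$, and $\eps t$ becomes $n_0r_0D_0t$.

\begin{corollary}[Smoluchowski's law]\label{cor:smol}
There are universal constants $\phi_0,c,C>0$ with the following property. Place spheres of radius $r_0$ independently and uniformly in a cube in $\R^3$, with number density $n_0$ and volume fraction at most $\phi_0$. Let a sphere of radius $r$ have diffusivity $D_0r_0/r$. Then for every $t\geq0$, all limit points of the number density $n_0\rho_t$ as the cube grows lie between
\[
\frac{c\,n_0}{1+n_0r_0D_0t}\qquad\text{and}\qquad\frac{C\,n_0}{1+n_0r_0D_0t}.
\]
\end{corollary}

Say that \emph{gelation} occurs if, for some fixed $t$, the laws of $N_t$ are not tight as $M\to\infty$. Theorem~\ref{thm:main}(i) and Proposition~\ref{prop:lower}(ii) locate the threshold. We do not treat the boundary case $a=-2$.

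\begin{corollary}
Let $\eps\leq\eps_0$ and let the initial positions be $A$-spread. Then gelation occurs if $a<-2$ and does not occur if $a>-2$.
\end{corollary}

\section{Establishing Proposition~\ref{prop:upper}}

We first construct the shadows and then use them to count the particles that join the tagged one.

\subsection{Shadows}\label{sec:shadows}

Let $k_i(u)$ be the smallest label in the droplet that contains $i$ at time $u$. The \emph{shadow} of $i$ is the continuous martingale
\[
Y_i(t)=x_i+\int_0^t\sqrt{D(N_i(u))}\,dB_{k_i(u)}(u).
\]
Put $W_i=\sup_{u\leq t}|Y_i(u)-x_i|$. Doob's inequality gives
\begin{equation}\label{eq:doob}
\E W_i^2\leq4\,\E|Y_i(t)-x_i|^2=8d\,\E\tau_i(t).
\end{equation}

Distinct droplets are driven by distinct Brownian motions. So, while $i$ and $j$ lie in different droplets, It\^o's formula applies to $Y_i-Y_j$ with generator
\begin{equation}\label{eq:gen}
\bigl(D(N_i)+D(N_j)\bigr)\Delta.
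\end{equation}
Once they lie in the same droplet, $Y_i-Y_j$ is constant. In particular, a harmonic function of $Y_i-Y_j$ is a local martingale until $Y_i-Y_j$ leaves the domain of that function.

\begin{lemma}\label{lem:shadow}
For all $u\leq t$,
\[
\bigl|(X_i-Y_i)(t)-(X_i-Y_i)(u)\bigr|\leq2d\,\bigl(r(N_i(t))-r(N_i(u))\bigr).
\]
Moreover, $|X_i(t)-Y_i(t)|\leq2d\,r(N_i(t))$.
\end{lemma}

\begin{proof}
The difference $X_i-Y_i$ changes only at mergers. Suppose that the droplet containing $i$ has mass $m$ and merges with one of mass $m'$. The two centers are at distance at most $2r(m+m')$, so $X_i$ moves by at most $2r(m+m')\,m'/(m+m')$. Since $1-v^{1/d}\geq(1-v)/d$ for $0\leq v\leq1$,
\[
r(m+m')-r(m)\geq\frac{r(m+m')}{d}\cdot\frac{m'}{m+m'}.
\]
Thus each jump of $X_i$ is at most $2d$ times the increase in the radius. Summing over the mergers in $(u,t]$ gives the first claim. Summing over those in $[0,t]$ gives the second.
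\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

Let $\delta=(2A)^{-1/d}$ and $\eps_0=(\delta/8d)^2$. Fix $\eps\leq\eps_0$, $t\geq0$ and $m\geq1$, and put
\[
\ell_0=\delta m^{1/d},\qquad b=8d\eps m^{1/d},\qquad p(\ell)=h\,(m^{1/d}/\ell)^{d-2}.
\]
The choice of $\eps_0$ gives $b\leq\sqrt\eps\,\ell_0\leq\ell_0/16$. Write $\ell_{ij}=|x_i-x_j|$, and let $H_{ij}$ be the event that $|Y_i(u)-Y_j(u)|\leq b$ for some $u\leq t$. We use $\P_0$ for probability conditional on the initial positions.

\begin{lemma}\label{lem:hit}
If $\ell_{ij}>\ell_0$, then
\[
\P_0(H_{ij})\leq Cp(\ell_{ij})\sum_{k\geq0}\Bigl(\P_0(W_i\geq2^{k-2}\ell_{ij})+\P_0(W_j\geq2^{k-2}\ell_{ij})\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_{ij}$ and $U=|Y_i-Y_j|$. Let $S_0$ be the first time that $U$ leaves $(\ell/2,2\ell)$. For $k\geq1$ let $S_k$ be the first time that $U=2^{k+1}\ell$. On $H_{ij}$ there is some $k\geq0$ such that $S_k\leq t$ and $U$ hits $b$ between times $S_k$ and $S_{k+1}$.

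If $S_k\leq t$, then $Y_i-Y_j$ has moved a distance at least $2^{k-1}\ell$ by time $t$. Hence $\max(W_i,W_j)\geq2^{k-2}\ell$.

At time $S_k$ we have $U\geq2^{k-1}\ell$. Apply optional stopping to the radial harmonic function on the annulus with radii $b$ and $2^{k+2}\ell$. Given the past at time $S_k$, the probability that $U$ next hits $b$ before $2^{k+2}\ell$ is at most
\[
(2b/\ell)^{d-2}\quad\text{if }d\geq3,\qquad\frac{\log8}{\log(\ell_0/b)}\leq\frac{2\log8}{\log(1/\eps)}\quad\text{if }d=2.
\]
Both bounds are at most $Cp(\ell)$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $F_i$ be the number of $j$ such that $\ell_{ij}>\ell_0$ and $H_{ij}$ occurs. Suppose that $m\leq N_i(t)<2m$. By Lemma~\ref{lem:shadow}, every $j$ in the droplet of $i$ satisfies
\[
|Y_i(t)-Y_j(t)|\leq4d\,r(2m)\leq b,
\]
so $H_{ij}$ occurs. At most $Z_i+A\ell_0^d=Z_i+m/2$ particles have $\ell_{ij}\leq\ell_0$. Hence $Z_i+F_i\geq m/2$, and Markov's inequality gives
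\begin{equation}\label{eq:markov}
\P(m\leq N_t<2m)\leq\frac2m\cdot\frac1M\sum_i\E[Z_i+F_i].
\end{equation}

We now sum Lemma~\ref{lem:hit} over ordered pairs $(i,j)$. Exchanging $i$ and $j$, which is the mass-transport principle for a finite system, shows that the terms involving $W_j$ have the same total as those involving $W_i$. Therefore
\begin{equation}\label{eq:mtp}
\sum_i\E F_i\leq C\sum_i\E\Bigl[\sum_{k\geq0}\sum_jp(\ell_{ij})\,\1\{\ell_0<\ell_{ij}\leq2^{2-k}W_i\}\Bigr].
\end{equation}

If $f\geq0$ is non-increasing, then integrating the definition of $Z_i$ over the level sets of $f$ gives
\[
\sum_jf(\ell_{ij})\leq f(0)Z_i+Ad\int_0^\infty f(\ell)\,\ell^{d-1}\,d\ell.
\]
Take $f(\ell)=p(\ell\vee\ell_0)\1\{\ell\leq2^{2-k}W_i\}$. It follows that the sum over $j$ in \eqref{eq:mtp} is at most
\[
ChZ_i+Chm^{1-2/d}\,4^{-k}W_i^2.
\]
That sum vanishes unless $2^k\leq4W_i/\ell_0$, which holds for at most $4W_i/\delta$ values of $k$. Since $h\leq1$ and $m\geq1$, the expression in brackets in \eqref{eq:mtp} is therefore at most
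\[
ChZ_iW_i+Chm^{1-2/d}W_i^2\leq C\bigl(Z_i^2+hm^{1-2/d}W_i^2\bigr).
\]

Insert this into \eqref{eq:markov}, and use \eqref{eq:doob} and the assumption on the initial positions. We obtain
\[
\P(m\leq N_t<2m)\leq C\bigl(m^{-1}+hm^{-2/d}\,\E\tau_t\bigr)\leq C(1+h\E\tau_t)\,m^{-2/d}.
\]
Applying this to $m,2m,4m,\dots$ and summing completes the proof.
\end{proof}

\section{Establishing Proposition~\ref{prop:lower}}

\subsection{Pairing nearby droplets}

For an interval $I$, let $n_u^I$ be the number of droplets at time $u$ whose mass lies in $I$. The next lemma shows that such droplets cannot remain plentiful for long.

\begin{lemma}\label{lem:pair}
Let $\eps\leq1/4$, $m\geq1$, $K\geq1$, $t\geq0$ and $T>0$. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $I=(m/2,m]$ and $J^*=12m^{-1}\#\{i\colon N_i(t)\leq m\}$, or
\item $d\geq3$, $a=d-2$, $I=[1,m]$ and $J^*=2n_t$.
\end{enumerate}
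Then, as $M\to\infty$ with the other parameters fixed,
\[
\frac1T\int_t^{t+T}\E n_u^I\,du\leq\frac{CM}{Km}+\frac{CK\log(eK)\,m^\gamma}{hT}\,\E J^*+o(M).
\]
\end{lemma}

\begin{proof}
Let $R=(Km)^{1/d}$. During $[t,t+T]$ we pair up droplets as follows. Whenever two unpaired droplets with masses in $I$ have centers within distance $R$, we pair them. This is done after all mergers at that instant are complete, and ties are broken by labels.

Suppose that a pair is formed at time $S$ from droplets with masses $m_1,m_2$ and smallest labels $i,j$. Its \emph{members} at later times are the droplets containing $i$ and $j$. For $u\geq S$ put
\[
z(u)=(X_i-X_j)(S)+(Y_i-Y_j)(u)-(Y_i-Y_j)(S).
\]
The pair is dissolved when one of two things happens.
\begin{itemize}
\item It \emph{separates}, meaning that $|z|$ reaches $2R$.
\item A member \emph{grows}, meaning that a merger brings it to at least $9/8$ times its mass at time $S$.
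\end{itemize}
In any merger the lighter droplet at least doubles its mass. Hence the members of a live pair are distinct, and no droplet belongs to two live pairs. Almost surely only finitely many pairs are formed, because there are fewer than $M$ mergers and the shadows are uniformly continuous on $[t,t+T]$.

Let $P_u$ be the number of live pairs at time $u$. Let $J$ be the number of pairs that are dissolved by growth or are still alive at time $t+T$. We will bound $P_u$ from below in terms of $n_u^I$, then its time integral from above in terms of $J$, and finally $J$ by $J^*$.

\smallskip
\emph{Step 1: there are many pairs.} Unpaired droplets with masses in $I$ have centers more than $R$ apart. So at most $C(1+L/R)^d$ of them have centers in $[-L,2L]^d$.

If a droplet of mass at most $m$ has its center outside this cube at time $u$, then by Lemma~\ref{lem:shadow} each of its particles $i$ has $|Y_i(u)-x_i|\geq L-2d\,r(m)$. Stop $Y_i$ when $N_i$ first exceeds $m$ and apply Chebyshev's inequality. For large $L$ this shows that the expected number of such droplets is at most
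\[
M\cdot\frac{2d\,(t+T)\max_{1\leq k\leq m}D(k)}{(L-2d\,r(m))^2}=o(M).
\]
Consequently, uniformly in $u\in[t,t+T]$,
\begin{equation}\label{eq:pigeon}
\E n_u^I\leq2\,\E P_u+\frac{CM}{Km}+o(M).
\end{equation}

\smallskip
\emph{Step 2: pairs lead to growth.} Consider a pair as above, and let $r_1=r(m_1)$ and $r_2=r(m_2)$. While the pair is alive, Lemma~\ref{lem:shadow} gives
\[
|z-(X_i-X_j)|\leq2d\bigl((9/8)^{1/d}-1\bigr)(r_1+r_2)\leq(r_1+r_2)/4.
\]
The members are disjoint, so $|X_i-X_j|>r_1+r_2$. Since $z$ is continuous, it stays in the annulus
\[
r_*\leq|z|\leq2R,\qquad\text{where }r_*=(r_1+r_2)/2\leq R/4,
\]
up to and including the time at which the pair is dissolved.

Let $g$ be the harmonic function on this annulus that equals $1$ on the inner boundary and $0$ on the outer boundary. Let $g_R$ be its value at radius $R$, so that
\[
g_R\geq\tfrac12(r_*/R)^{d-2}\quad\text{if }d\geq3,\qquad g_R=\frac{\log2}{\log(2R/r_*)}\quad\text{if }d=2.
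\]
Define
\[
w(z)=g(z)-g_R\Bigl(1-\frac{|z|^2}{4R^2}\Bigr).
\]
Then $w\leq1$ on the annulus, $w\geq0$ where $|z|\leq R$, and $w=0$ where $|z|=2R$. Also $\Delta w=d\,g_R/(2R^2)$.

By \eqref{eq:gen}, the drift of $w(z(u))$ is at least $cD(m_1)g_R/R^2$. If $d\geq3$, this is at least
\[
c\,m_1^{-a/d}\,(\eps m_1^{1/d})^{d-2}R^{-d}=\frac{c\,h\,m_1^{1-\gamma}}{Km}.
\]
Here $m_1$ is comparable to $m$ in case (a), and $\gamma=1$ in case (b). If $d=2$, then we are in case (a), and $\log(2R/r_*)\leq C\log(1/\eps)\log(eK)$. In every case the drift is at least
\[
\lambda=\frac{c\,h\,m^{-\gamma}}{K\log(eK)}.
\]

Apply It\^o's formula to $w(z(u))$ over the lifetime of each pair, and sum over the pairs. For fixed $M$ the martingale terms add up to a stochastic integral with a bounded integrand, which has mean zero. Each pair starts with $w\geq0$. It ends with $w=0$ if it separates, and with $w\leq1$ otherwise. Hence
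\begin{equation}\label{eq:ito}
\lambda\int_t^{t+T}\E P_u\,du\leq\E J.
\end{equation}

\smallskip
\emph{Step 3: growth is limited.} We show that $J\leq J^*$. In case (b), there are $n_t-n_{t+T}$ mergers in $(t,t+T]$, and each dissolves at most two pairs. At most $n_{t+T}$ pairs are alive at the end. Thus $J\leq2n_t$.

In case (a), for each pair counted by $J$ choose a member that has grown, or either member if the pair is still alive. Charge one unit to every particle that belonged to this member when the pair was formed. Each such pair creates more than $m/2$ charges, and only particles with $N_i(t)\leq m$ are charged.

Now list the pairs that charge a given particle in order of formation. Its masses at the formation times lie in $(m/2,m]$, and each is at least $9/8$ times the previous one. Since $(9/8)^6>2$, the particle is charged at most six times. Thus $Jm/2\leq6\,\#\{i\colon N_i(t)\leq m\}$, as required.

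The lemma follows from \eqref{eq:pigeon}, \eqref{eq:ito} and the bound $J\leq J^*$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Write $q(m,t)=\limsup\P(N_t\leq m)$. By size-biasing, $\P(N_u\in I)\leq m\,\E n_u^I/M$ for $I=(m/2,m]$. Case (a) of Lemma~\ref{lem:pair}, applied on the time interval $[t/2,t]$, therefore gives
\[
\limsup\frac2t\int_{t/2}^t\P(m/2<N_u\leq m)\,du\leq\frac CK+CK\log(eK)\,v
\]
for every $K\geq1$, where $v=m^\gamma q(m,t/2)/(ht)$.

Let $0<\beta<1/2$. If $0<v\leq1$ we take $K=v^{-\beta}$. If $v=0$ we let $K\to\infty$, and if $v>1$ we use that the left side is at most one. In all cases,
\begin{equation}\label{eq:class}
\limsup\frac2t\int_{t/2}^t\P(m/2<N_u\leq m)\,du\leq C_\beta\Bigl(\frac{m^\gamma\,q(m,t/2)}{ht}\Bigr)^\beta.
\end{equation}
Since $N_u$ is non-decreasing in $u$, we also have
\begin{equation}\label{eq:mono}
\P(N_t\leq m)\leq\frac2t\int_{t/2}^t\P(N_u\leq m)\,du.
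\end{equation}

\begin{proof}[Proof of (i)]
Apply \eqref{eq:class} to each of the finitely many masses $2^{-k}m\geq1$ with $k\geq0$. Since $\gamma>0$ and $q$ is non-decreasing in its first argument, summing and using \eqref{eq:mono} gives
\[
q(m,t)\leq C_\beta\bigl(\xi\,q(m,t/2)\bigr)^\beta,\qquad\text{where }\xi=m^\gamma/(ht).
\]
Iterating $n$ times and then using $q\leq1$, we obtain
\[
q(m,t)\leq C_{\beta,n}\,\xi^{\beta+\beta^2+\dots+\beta^n}.
\]
Given $\theta<1$, choose $\beta$ and $n$ so that the exponent is at least $\theta$. This proves the claim when $\xi\leq1$, and the claim is trivial when $\xi>1$.
\end{proof}

\begin{proof}[Proof of (ii)]
Apply \eqref{eq:class} with $\beta=1/3$ to the masses $2^k$ with $0\leq k\leq\lceil\log_2m\rceil$, and bound $q$ on the right side by one. Since $\gamma<0$, \eqref{eq:mono} gives
\[
q(m,t)\leq C(ht)^{-1/3}\sum_{k\geq0}2^{k\gamma/3}\leq C(ht)^{-1/3}.\qedhere
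\]
\end{proof}

\begin{proof}[Proof of (iii)]
Here $\gamma=1$. Write $\bar\rho(t)=\limsup\rho_t$. At most $M/m$ droplets have mass greater than $m$, so $n_u^{[1,m]}\geq n_{t+T}-M/m$ for $u\leq t+T$. Case (b) of Lemma~\ref{lem:pair} with $K=1$ gives a constant $C_0\geq1$ such that
\[
\bar\rho(t+T)\leq\frac{C_0}m+\frac{C_0m}{hT}\,\bar\rho(t)
\]
for all $m\geq1$, $t\geq0$ and $T>0$.

Let $t_0=0$ and $t_k=t_{k-1}+4C_02^k/h$. Taking $m=2^k$ and $T=t_k-t_{k-1}$, we find
\[
\bar\rho(t_k)\leq C_02^{-k}+\bar\rho(t_{k-1})/4.
\]
Since $\bar\rho(0)\leq1$, induction gives $\bar\rho(t_k)\leq2C_02^{-k}$. Finally, $t_k\leq8C_02^k/h$ and $\bar\rho$ is non-increasing, so $\bar\rho(t)\leq C/(1+ht)$ for all $t$.
\end{proof}

\end{document}
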